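\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\D{\mathcal{D}}
\def\L{\mathcal{L}}
\def\W{\mathcal{W}}
\def\SL{\mathrm{SL}}
\def\Ad{\mathrm{Ad}}
\def\sys{\mathrm{sys}}

\title{Approximating numbers with bounded partial quotients by algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khintchine's theorem fails on every set of numbers with bounded partial quotients. We ask whether it is restored when the rationals are replaced by algebraic numbers of degree at most $n$. For each $n\geq 2$ we prove that it is, on every continued fraction Cantor set whose dimension is close enough to one in terms of $n$. For exponents near the critical one, we also find the Hausdorff dimension of the very well approximable points in such a set. In this range the Baker--Schmidt theorem therefore holds within the badly approximable numbers.

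These results come from an effective equidistribution theorem for fractal measures on the Veronese curve. Its proof uses the modular symmetry of the Cantor set, which is also the cause of the failure in degree one.
\end{abstract}

\section{Introduction}
The \emph{height} $H(\alpha)$ of an algebraic number $\alpha$ is the largest absolute value of a coefficient of its minimal polynomial over $\Z$. Let $\mathbb{A}_n$ be the set of real algebraic numbers of degree at most $n$. For $\psi:[1,\infty)\to\R_{\geq 0}$ put
$$W_n(\psi):=\big\{x\in\R: |x-\alpha|<\psi(H(\alpha))\textrm{ for infinitely many }\alpha\in\mathbb{A}_n\big\}.$$
Koksma's exponent $w_n^*(x)$ is the supremum of those $w$ for which $x\in W_n(H\mapsto H^{-w-1})$. The metric theory of these objects rests on two theorems. For $n=1$ they are the theorems of Khintchine and of Jarn\'{\i}k and Besicovitch.

\begin{thm}[Beresnevich \cite{Ber}]\label{Ber}
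Let $\psi$ be non-increasing. Then $W_n(\psi)$ has zero or full Lebesgue measure according as $\sum_{H=1}^\infty H^n\psi(H)$ converges or diverges.
\end{thm}

\begin{thm}[A. Baker and Schmidt \cite{BS}]\label{BS}
For $w\geq n$ the set $\{x:w_n^*(x)\geq w\}$ has Hausdorff dimension $(n+1)/(w+1)$.
\end{thm}

Which parts of this theory survive on a Cantor set? The question goes back to Mahler, and Kleinbock, Lindenstrauss and Weiss \cite[\S 10]{KLW} asked in particular for Khintchine type theorems for fractal measures. For rational approximation and self-similar measures, Khalil and L\"uthi \cite{KL} gave an answer for rational systems of large dimension. B\'enard, He and Zhang \cite{BHZ1,BHZ2} then removed these restrictions. Shao \cite{Shao} extended their theorem to $C^{1+\alpha}$ images of self-similar measures, and lists general nonlinear repellers and fractal measures on manifolds as open cases. As for Theorem \ref{BS}, Bugeaud and Durand \cite[Conjecture 3]{BD} have conjectured an analogue for the middle third Cantor set. See \cite{HL} for progress when $n=1$.

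We consider the sets of numbers whose partial quotients lie in a given finite set. They are nonlinear, and when $n\geq2$ the problem concerns their images on the curve $(x,x^2,\ldots,x^n)$. There is also an arithmetic obstacle. Every point of such a set is badly approximable, so for $n=1$ the analogue of Theorem \ref{Ber} is false, however large the dimension. A proof for $n\geq 2$ has to use something that is unavailable in degree one.
\\

\noindent\textbf{Notation.} We fix $n\geq2$ and put $d=n+1$. The letters $c$ and $C$ denote small and large positive constants that may change from line to line. When they occur in exponents they depend only on $n$. Constants implied by $O$, $\ll$ and $\asymp$ may also depend on the Cantor set and on the parameter $\eta$ below.

\subsection{Continued fraction Cantor sets}
Let $\D\subset\N$ be finite with at least two elements. Let $X=X_\D$ be the set of irrationals in $(0,1)$ with all partial quotients in $\D$. It is the attractor of the maps $\phi_i(x)=1/(i+x)$, $i\in\D$. For a word $I=(i_1,\ldots,i_k)$ write $\phi_I=\phi_{i_1}\circ\cdots\circ\phi_{i_k}$, and call $X_I=\phi_I(X)$ a \emph{cylinder}. Put $\delta=\dim_H X$, and let $\mu$ be $\delta$-dimensional Hausdorff measure on $X$, normalised to have mass one.

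For small $r$ let $\W(r)$ be the set of words indexing the maximal cylinders of diameter at most $r$. We use the following standard consequences of bounded distortion \cite[Chapters 4 and 5]{Fal}.
\begin{itemize}
\item $\mu(B(x,r))\asymp r^\delta$ for $x\in X$.
\item The cylinders $X_I$, $I\in\W(r)$, partition $X$ and are at distance $\gg r$ from one another. They satisfy $\mu(X_I)\asymp r^\delta$, and $|\phi_I'|\asymp r$ on $[0,1]$.
\item $\int_{X_I}f\,d\mu=\int f(\phi_I(y))\,|\phi_I'(y)|^\delta\,d\mu(y)$.
\end{itemize}
Jarn\'{\i}k \cite{Jar} proved that the dimension of $X_{\{1,\ldots,N\}}$ tends to $1$ as $N\to\infty$.

It follows from \cite{KLW} that $w_n^*(x)=n$ for $\mu$ almost every $x$. In the other direction, S. Baker \cite[\S 5]{Bak} showed that $\{x\in X:w_2^*(x)\geq w\}$ has positive dimension for every $w$.

\subsection{Statement of results}
For each $n\geq 2$ there are constants $\delta_n<1$ and $\varepsilon_n>0$ for which the statements below hold.

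\begin{thm}\label{Khintchine}
Suppose $\delta>\delta_n$, and let $\psi$ be non-increasing. Then
$$\mu(W_n(\psi))=\begin{cases}0&\textrm{if }\sum_{H}H^n\psi(H)<\infty,\\ 1&\textrm{if }\sum_{H}H^n\psi(H)=\infty.\end{cases}$$
\end{thm}

\begin{thm}\label{dimension}
Suppose $\delta>\delta_n$ and $n\leq w\leq n+\varepsilon_n$. Then
$$\dim_H\{x\in X:w_n^*(x)\geq w\}=\delta-1+\frac{n+1}{w+1}.$$
\end{thm}

Both theorems apply to $\D=\{1,\ldots,N\}$ for all large $N$. Letting $N\to\infty$ and using Theorem \ref{BS} gives the next statement.

\begin{cor}\label{Bad}
For $n\leq w\leq n+\varepsilon_n$, the badly approximable $x$ with $w_n^*(x)\geq w$ form a set of Hausdorff dimension $(n+1)/(w+1)$.
\end{cor}

\begin{remark}
Some upper bound on $w$ is necessary in Theorem \ref{dimension}, since the formula is negative for large $w$. The hypothesis $\delta>\delta_n$ is a limitation of our method. We have not computed $\delta_n$.
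\end{remark}

The proofs take place in the space $\L=\SL_d(\R)/\SL_d(\Z)$ of unimodular lattices, with its invariant probability measure $m$. Fix a right invariant Riemannian metric on $\SL_d(\R)$, and give $\L$ the quotient metric truncated at $1$. For a real function $f$, let $\|f\|$ be the sum of its supremum norm and its Lipschitz constant. For $t\geq 0$ put $K=K_t=e^{dt}$ and
$$\Lambda_t(x):=\Big\{\Big(e^{nt}P(x),\,e^{-t}P'(x),\ldots,e^{-t}\frac{P^{(n)}(x)}{n!}\Big):P\in\Z[Y],\ \deg P\leq n\Big\}\in\L.$$

\begin{thm}\label{fractal}
There is $\eta_0\in(0,1/8)$, depending only on $n$, with the following property. Suppose $\delta>\delta_n$ and $0<\eta\leq\eta_0$. If $\omega:X\to[-1,1]$ has Lipschitz constant at most $K^{1-2\eta}$, then
$$\int\omega(x)f(\Lambda_t(x))\,d\mu(x)=\int\omega\,d\mu\int f\,dm+O(\|f\|K^{-c\eta}).$$
\end{thm}

We deduce this from a statement about Lebesgue measure.

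\begin{thm}\label{curve}
For every Lipschitz function $\Psi$ on $[0,1]\times\L$,
$$\int_0^1\Psi(x,\Lambda_t(x))\,dx=\int_0^1\!\!\int\Psi\,dm\,dx+O(\|\Psi\|K^{-c}).$$
\end{thm}

\begin{remark}
Without a rate, Theorem \ref{curve} is due to Shah \cite{Shah}. For $n=2$ a rate was obtained by Yang \cite{Yang}. We need all $n$, and give a proof by the method of Einsiedler, Margulis and Venkatesh \cite{EMV}, in the $p$-adic form of \cite{EMMV}. The theorem of \cite{EMMV} is for maximal subgroups and that of \cite{ELMW} is for compact quotients, so neither can be quoted here when $n\geq3$.
\end{remark}

Section \ref{prelim} collects estimates on the space of lattices. Theorem \ref{curve} is proved in Section \ref{sec curve} and Theorem \ref{fractal} in Section \ref{sec fractal}. The Diophantine consequences are drawn in Section \ref{sec dioph}, and Section \ref{sec further} contains some questions.

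\section{Preliminaries}\label{prelim}
\subsection{The action of $\SL_2$ on polynomials}
Identify $\R^d$ with the polynomials of degree at most $n$ through the basis $e_j=Y^j$, $0\leq j\leq n$. Rows and columns of matrices are numbered from $0$. Define the irreducible representation $\iota:\SL_2\to\SL_d$ by
$$\iota(h)P=(a_3Y+a_4)^nP\Big(\frac{a_1Y+a_2}{a_3Y+a_4}\Big),\qquad h^{-1}=\begin{pmatrix}a_1&a_2\\a_3&a_4\end{pmatrix}.$$
Let $u_x\in\SL_2$ be the unipotent element with $\iota(u_x)P=P(Y+x)$. Put $Z=\mathrm{diag}(n,-1,\ldots,-1)$ and $g_t=\exp(tZ)$. Then $\Lambda_t(x)=g_t\iota(u_x)\Z^d$.

Let $B\subset\SL_2(\R)$ be the lower triangular group. For $b\in B$ the matrix $\iota(b)$ is lower triangular. Conjugating a lower triangular matrix by $g_t$ divides the entries in positions $(j,0)$, $j\geq1$, by $K$ and leaves the others unchanged.

Put $v_t(s)=g_t\iota(u_{s/K})g_{-t}$, and let $v(s)$ be the elementary matrix with $s$ in position $(0,1)$. The top row of $v_t(s)$ is $(1,s,s^2/K,\ldots,s^n/K^{n-1})$. For $|s|\leq K$,
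\begin{equation}\label{v}
\Lambda_t(x+s/K)=v_t(s)\Lambda_t(x),\qquad v_t(s)=v(s)+O\big((|s|+s^2)/K\big).
\end{equation}
In particular $x\mapsto\Lambda_t(x)$ has Lipschitz constant $O(K)$.

Let $\nu_t$ be the image of the invariant probability measure on $\SL_2(\R)/\SL_2(\Z)$ under $h\mapsto g_t\iota(h)\Z^d$. It is invariant under every $v_t(s)$.

The representation $\iota$ preserves a nonzero bilinear form, unique up to scaling. We represent it by a primitive integer matrix $J$, which is symmetric for even $n$ and alternating for odd $n$. Let $\mathcal{F}$ be the space of all real bilinear forms with the same symmetry as $J$. It is an irreducible representation of $\SL_d(\R)$.

\subsection{Quoted results}
We use the following facts.
\begin{itemize}
\item \emph{Mixing} \cite{KM96}. For $\det g=\pm1$,
\begin{equation}\label{mixing}
\int f_1(g\Lambda)f_2(\Lambda)\,dm=\int f_1\,dm\int f_2\,dm+O(\|f_1\|\|f_2\|\|g\|^{-c}).
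\end{equation}
\item \emph{The Siegel--Rogers bound} \cite{Rog}. Let $k\in\{1,2\}$ and let $E\subset(\R^d)^k$ be Borel. The set of lattices containing a linearly independent $k$-tuple from $E$ has $m$-measure at most the volume of $E$. Here $d\geq 3$ is used.
\item \emph{Non-divergence} \cite[Theorem 5.2]{KM98}. Let $A(x)$ be an invertible $l\times l$ matrix whose entries are polynomials of bounded degree. Suppose that $\sup_{x\in[0,1]}\|A(x)(w_1\wedge\cdots\wedge w_k)\|\gg1$ for all independent $w_1,\ldots,w_k\in\Z^l$. Then the set of $x\in[0,1]$ for which $A(x)\Z^l$ has a nonzero vector shorter than $\rho$ has measure $O(\rho^{\alpha})$. The exponent $\alpha\in(0,1]$ depends only on $l$ and the degree.
\item \emph{Dynkin's classification} \cite{Dyn}; see also \cite[Chapter 11]{Katz}. In characteristic zero, a proper Lie subalgebra of $\mathfrak{sl}_d$ containing $d\iota(\mathfrak{sl}_2)$ preserves $J$.
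\end{itemize}

\subsection{Non-concentration}
The next lemma is a case of the linear lemma in \cite{Shah}. For this curve it has a short proof.

\begin{lemma}\label{expansion}
Let $V$ be a representation of $\SL_d$ defined over $\Q$, with a fixed lattice of rational vectors. If $w$ lies in this lattice and is not fixed by $\SL_d$, then $\sup_{x\in[0,1]}\|g_t\iota(u_x)w\|\gg e^t$, uniformly in $w$ and $t\geq0$.
\end{lemma}
\begin{proof}
The eigenvalues of $Z$ on $V$ are integers. Let $V^-$ be the sum of the eigenspaces with non-positive eigenvalue. The fixed vectors form a rational subspace, so $w$ is at distance $\gg1$ from it. By compactness it is enough to prove that any real vector $w$ with $\iota(u_x)w\in V^-$ for all $x\in[0,1]$ is fixed.

The space $V^-$ is stable under $\iota(B)$. By Zariski density, $\iota(k)w\in V^-\otimes\C$ for all $k\in\mathrm{SU}(2)$. Take a Hermitian product on $\C^d$ invariant under $\iota(\mathrm{SU}(2))$, and one on $V\otimes\C$ invariant under the resulting special unitary group. The $e_j$ are orthogonal, so $Z$ is self-adjoint on both spaces.

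Put $Z_k=\iota(k)^{-1}Z\iota(k)$. Then $\langle Z_kw,w\rangle\leq0$, with equality only if $Z_kw=0$. By Schur's lemma the average of $Z_k$ over $\mathrm{SU}(2)$ is zero. Hence $Z_kw=0$ for every $k$.

Now $(Z_k+1)/d$ runs over the orthogonal projections onto the lines $\C(aY+b)^n$. These projections span all matrices. Indeed, if $\langle A(1+zY)^n,(1+zY)^n\rangle=0$ for all $z\in\C$, then $A=0$ because the functions $z^i\bar z^j$ are independent. So the $Z_k$ span $\mathfrak{sl}_d(\C)$, and $w$ is fixed.
\end{proof}

Write $\sys(\Lambda)$ for the length of a shortest nonzero vector of $\Lambda$.

\begin{lemma}\label{nonconc}
\begin{enumerate}
\item For $0<\rho\leq1$ we have $\nu_t\{\sys<\rho\}\ll\rho^c$.
\item Let $L\geq1$ and $e^{-t/2}\leq\rho\leq1$. Consider the lattices on which some nonzero $F\in\mathcal{F}$ with $\|F\|\leq L$ and $|F(e_0,e_2)|\leq\rho L$ takes only integer values. They form a set of $\nu_t$-measure $O(L\rho^c)$.
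\end{enumerate}
\end{lemma}
\begin{proof}
Let $T\geq1$. Outside a set of measure $O(T^{-c})$, each point of $\SL_2(\R)/\SL_2(\Z)$ has a representative $bu_x$ with $b\in B$, $\|b\|\leq T$ and $x\in[0,1]$. In these coordinates Haar measure is a product $db\,dx$, and the $b$ in question have mass $O(T^C)$. We estimate the measure of the relevant $x$ for each fixed $b$, and then take $T$ to be a small power of $1/\rho$.

For statement 1, Lemma \ref{expansion} and non-divergence show that $\{x:\sys(\Lambda_t(x))<\rho\}$ has measure $O(\rho^c)$. The factor $g_t\iota(b)g_{-t}$ changes lengths by at most $O(T^C)$, and the statement follows.

For statement 2 let $l=\dim\mathcal{F}$. Let $D$ be the linear map of $\mathcal{F}$ that fixes the hyperplane $\{F(e_0,e_2)=0\}$ and stretches its normal by $1/\rho$. Apply non-divergence to
$$A(x)=\rho^{1/l}D\,g_t\iota(bu_x),$$
acting on the integer forms. This map has determinant $1$. Since $\mathcal{F}$ is irreducible, a nonzero decomposable $k$-vector with $0<k<l$ is not fixed by $\SL_d$. By Lemma \ref{expansion} the corresponding supremum is $\gg\rho T^{-C}e^t\gg1$. A form as in the statement gives a vector of length $O(L\rho^{1/l})$. The total measure is therefore $O(T^{-c}+T^CL\rho^c)$.
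\end{proof}

\section{Proof of Theorem \ref{curve}}\label{sec curve}
Most of this section is devoted to the following statement.

\begin{prop}\label{orbit}
$\int f\,d\nu_t=\int f\,dm+O(\|f\|K^{-c})$.
\end{prop}

By reduction theory there is a Borel choice of $g(\Lambda)\in\SL_d(\R)$ with $\Lambda=g(\Lambda)\Z^d$ and $\|g(\Lambda)^{\pm1}\|\ll\sys(\Lambda)^{-C}$. If $\Lambda=g_t\iota(h)\Z^d$, then $g(\Lambda)=g_t\iota(h)\gamma$ for some $\gamma\in\SL_d(\Z)$. Thus for $\nu_t$ almost every $\Lambda$ the Gram matrix
$$M(\Lambda):=g(\Lambda)^{\top}g_{-t}Jg_{-t}\,g(\Lambda)=\gamma^{\top}J\gamma$$
is a primitive integer matrix.

\subsection{Gram matrices in residue classes}
\begin{lemma}\label{Gram}
There are $A,\epsilon>0$, depending only on $n$, with the following property. If $e^{-\epsilon t}\leq\theta\leq\epsilon$ and $q\geq\theta^{-A}$ is an integer, then for every integer matrix $M$,
$$\nu_t\{\Lambda:\sys(\Lambda)\geq\theta,\ M(\Lambda)\equiv M\bmod q\}<\theta.$$
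\end{lemma}
\begin{proof}
Call this set $E$ and let $l=\dim\mathcal{F}$. Put $R_j=\theta^{-A_j}$, where $0=A_0<A_1<\cdots<A_l<A$ and each exponent is large in terms of the previous one. Take $\epsilon$ small in terms of all of them.

A measure preserving map returns all points of $E$ to $E$ within $N$ steps, apart from a set of measure at most $1/N$. Apply this to the maps $v_t(R_j)$. Outside a set of measure $O(\theta^2)$, each $\Lambda\in E$ has times $s_j\in[R_j,R_j\theta^{-2}]$, $1\leq j\leq l$, for which $\Lambda_j:=v_t(s_j)\Lambda\in E$. Fix such a $\Lambda$ and put
$$\gamma_j=g(\Lambda)^{-1}v_t(-s_j)g(\Lambda_j)\in\SL_d(\Z).$$
Then $\|\gamma_j\|\ll\theta^{-C}R_j$. As $v_t(s)$ preserves $g_{-t}Jg_{-t}$, we have
$$\gamma_j^{\top}M(\Lambda)\gamma_j=M(\Lambda_j)\equiv M(\Lambda)\bmod q.$$

Let $U_j\subset\mathcal{F}$ be the space of forms fixed by $\gamma_1,\ldots,\gamma_j$, with $U_0=\mathcal{F}$. The integer linear system defining $U_l$ has the primitive solution $M(\Lambda)$ modulo $q$. So $q$ divides each of its $l\times l$ minors. These minors are smaller than $q$, so they vanish and $U_l\neq0$. It follows that $U_{j-1}=U_j$ for some $1\leq j\leq l$.

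By Cramer's rule $U_{j-1}$ contains a nonzero integer matrix $M'$ of norm $O((R_{j-1}/\theta)^C)$. The form $F=g(\Lambda)^{-\top}M'g(\Lambda)^{-1}$ is integer valued on $\Lambda$. Since $\gamma_j$ fixes $M'$,
$$v_t(-s_j)^{\top}Fv_t(-s_j)=g(\Lambda_j)^{-\top}M'g(\Lambda_j)^{-1}.$$
Both $F$ and this form have norm at most $L=(R_{j-1}/\theta)^C$. We have $s_j^3\leq K$, so evaluating at $(e_1,e_2)$ and using \eqref{v} gives
$$F(e_1,e_2)-s_jF(e_0,e_2)=O(L).$$
Hence $|F(e_0,e_2)|\ll L/R_j$. By Lemma \ref{nonconc} this confines $\Lambda$ to a set of measure $O(LR_j^{-c})=O(\theta^2)$. Summing over $j$ gives $\nu_t(E)\ll\theta^2$.
\end{proof}

\subsection{A $p$-adic extension}
Fix a prime $p$. For $l\in\{2,d\}$ let
$$\Omega_l=(\SL_l(\R)\times\SL_l(\Q_p))/\SL_l(\Z[1/p])=(\SL_l(\R)\times\SL_l(\Z_p))/\SL_l(\Z).$$
The second equality is strong approximation, and it gives a projection $\Omega_d\to\L$. Each $z\in\Omega_d$ has a unique representative $(g(\Lambda),k(z))$, where $\Lambda$ is its image in $\L$ and $k(z)\in\SL_d(\Z_p)$.

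Let $\sigma=\sigma_t$ be the image under $g_t\iota$ of the invariant probability measure on $\Omega_2$. It projects to $\nu_t$. Since $g_t$ acts only on the real coordinate, $\sigma$ is invariant under $H:=\iota(\SL_2(\Q_p))$. For $\sigma$ almost every $z$ we have
\begin{equation}\label{kJk}
k(z)^{\top}Jk(z)=M(\Lambda).
\end{equation}

We need two standard bounds towards the Ramanujan conjectures; see \cite{COU} and \cite[\S4]{EMMV}. First, let $f\in L^2(\Omega_2)$ have mean zero and be fixed by the principal congruence subgroup of level $p^j$ in $\SL_2(\Z_p)$. Then
\begin{equation}\label{tau}
|\langle hf,f\rangle|\ll p^{Cj}\|h\|^{-c}\|f\|_2^2\qquad(h\in\SL_2(\Q_p)).
\end{equation}
Second, let $f\in L^2(\L)$ have mean zero and regard it as a function on $\Omega_d$. For $a\in\SL_d(\Q_p)$, the Hecke operator $T_af(z)=\int_{\SL_d(\Z_p)}f(akz)\,dk$ satisfies
\begin{equation}\label{Hecke}
\|T_af\|_2\ll\|a\|^{-c}\|f\|_2.
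\end{equation}

For $g=(g_\infty,g_p)$ put $|g|=\min\{1,\mathrm{dist}(g_\infty,1)+\|g_p-1\|\}$, where $p$-adic matrices carry the maximum norm. Give $\Omega_d$ the metric $\inf\{|g|:z'=gz\}$. An element $g\in\SL_d(\Q_p)$ acts with Lipschitz constant at most $\|g\|\|g^{-1}\|$. For probability measures let $\mathbf{d}(\sigma_1,\sigma_2)$ be the supremum of $\int f\,d\sigma_1-\int f\,d\sigma_2$ over $1$-Lipschitz $f$. Put $\Delta(g)=\mathbf{d}(g\sigma,\sigma)$. For $g,g'\in\SL_d(\Q_p)$,
\begin{equation}\label{Delta}
\Delta(gg')\leq\Delta(g)+\|g\|\|g^{-1}\|\Delta(g'),\qquad\Delta(g)\leq|g|,\qquad\Delta|_H=0.
\end{equation}

For small $\rho$, partition $\{\sys\geq\rho\}\subset\Omega_d$ into $O(\rho^{-C})$ \emph{$\rho$-cells}. A cell prescribes $g(\Lambda)$ to within distance $\rho$, and prescribes $k(z)$ modulo the least power of $p$ exceeding $1/\rho$. By Lemma \ref{nonconc} the cells cover all but $O(\rho^c)$ of the mass of $\sigma$.

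Write $u(s)=\iota(u_s)\in H$ for $s\in\Q_p$. Given a small $\theta>0$, let $\sigma_z$ be the law of $u(s)z$ for $s$ uniform in $\{|s|_p\leq1/\theta\}$. Put $e(z)=\mathbf{d}(\sigma_z,\sigma)$.

\begin{lemma}\label{ergodic}
$\int e\,d\sigma\ll\theta^c$, uniformly in $t$.
\end{lemma}
\begin{proof}
We have $e(z)\ll\rho^c+\sum_E|\sigma_z(E)-\sigma(E)|$, where $E$ runs over the $\rho$-cells. Pull $1_E-\sigma(E)$ back to $\Omega_2$ and apply \eqref{tau}. This bounds the $L^2(\sigma)$ norm of each summand by $O(\rho^{-C}\theta^c)$. Now take $\rho$ to be a small power of $\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{orbit}}
Suppose the proposition is false. Then there is a sequence of times $t\to\infty$ along which $\mathbf{d}(\nu_t,m)\geq e^{-o(t)}$. Call a quantity \emph{negligible} if it is $O(e^{-\kappa t})$ along this sequence for some $\kappa>0$.

Call $w\in\mathfrak{g}:=\mathfrak{sl}_d(\Q_p)$ \emph{admissible} if $\sup_s\Delta(\exp(sw))$ is negligible, where $s$ ranges over some fixed neighbourhood of $0$ in $\Q_p$. Let $\mathfrak{s}$ be the span of the admissible vectors. By \eqref{Delta} it is stable under $\Ad(\exp(sw))$ for admissible $w$ and small $s$. So it is a Lie algebra, and it contains the Lie algebra $\mathfrak{h}$ of $H$. We pass to a subsequence for which $\dim\mathfrak{s}$ is maximal.

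Let $S$ be the compact group obtained by exponentiating a sufficiently small ball in $\mathfrak{s}$. Take an admissible basis $(w_i)$ of $\mathfrak{s}$. Each element of $S$ is a product $\prod_i\exp(s_iw_i)$ with all $s_i$ small, so $\sup_S\Delta$ is negligible.

\begin{lemma}\label{all}
$\mathfrak{s}=\mathfrak{g}$.
\end{lemma}
\begin{proof}
Suppose not. Then $S$ preserves $J$ by Dynkin's classification. Write $u(s)=\exp(sN)$, so that $N$ is differentiation. As an $\mathfrak{h}$-module, $\mathfrak{g}=V_1\oplus\cdots\oplus V_n$, where $V_k$ is irreducible of dimension $2k+1$ with highest weight vector $N^k$. Hence $\mathfrak{s}$ is a sum of some of the $V_k$. Let $\mathfrak{r}$ be the sum of the others. It is the orthogonal complement of $\mathfrak{s}$ for the trace form, so it is stable under $\Ad(S)$.

Put $\theta=e^{-\epsilon t}$, where $\epsilon>0$ is a small constant. None of the exponents of $\theta$ below depends on $\epsilon$, so it may be chosen last.

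\medskip\noindent\emph{Step 1: two nearby points.} We claim that there is $A=A(n)$ such that every set of $\sigma$-measure at least $1/2$ contains points $z,z'$ with
\begin{equation}\label{pair}
z'=(g_\infty,\exp(r)a)z,\quad a\in S,\quad r\in\mathfrak{r},\quad|g_\infty|\ll\theta^{4n},\quad\theta^A\leq\|r\|\ll\theta^{4n}.
\end{equation}
Such a set meets some $\theta^{4n}$-cell in measure at least $\theta^C$. Apply Lemma \ref{Gram} with $\theta^C$ in place of $\theta$ and with $q$ a power of $p$. It gives $z,z'$ in this intersection whose Gram matrices are at $p$-adic distance at least $\theta^A$. By the inverse function theorem $k(z')k(z)^{-1}=\exp(r)a$ with $a\in S$, $r\in\mathfrak{r}$ and $\|r\|\ll\theta^{4n}$. Since $a$ preserves $J$, equation \eqref{kJk} shows that the two Gram matrices are within $\|r\|$ of each other. This proves the claim.

\medskip\noindent\emph{Step 2: making the points generic.} Let
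$$E(z)=\sum_T\ \mathop{\mathrm{avg}}_{|s|_p\leq T}e(u(s)z),$$
where $T$ runs over the powers of $p$ in $[1,\theta^{-A-1}]$. By Lemma \ref{ergodic} and invariance, $\int E\,d\sigma\ll\theta^c$. The Lipschitz constant of $E$ is $O(\theta^{-C})$. So for $\epsilon$ small enough, $\int E(az)\,d\sigma(z)\ll\theta^c$ uniformly in $a\in S$. We may therefore choose the points in \eqref{pair} so that the averages of $E$ over $Sz$ and $Sz'$ are $O(\theta^c)$.

For nonzero $r\in\mathfrak{r}$, the function $a_1\mapsto[N,\Ad(a_1)r]$ on $S$ is given by a convergent power series. It is not identically zero, because $\mathfrak{r}$ has no trivial $\mathfrak{h}$-submodule. Its zero set is therefore null. By compactness of the unit sphere of $\mathfrak{r}$, its norm is $\gg\|r\|$ on at least half of $S$.

By Markov's inequality we can pick $a_1$ in this half with $E(a_1az)+E(a_1z')\ll\theta^c$. Replace $z,z',r$ by $a_1az$, $a_1z'$, $\Ad(a_1)r$. Then \eqref{pair} holds with $a=1$, and in addition
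$$E(z)+E(z')\ll\theta^c,\qquad\|[N,r]\|\gg\theta^A.$$

\medskip\noindent\emph{Step 3: drift.} Write $P(s)=\Ad(u(s))r=\sum_{j=0}^{2n}s^jr_j$. Then $\|r_j\|\ll\theta^{4n}$ for all $j$, and $\|r_1\|\gg\theta^A$. Let $T$ be the largest power of $p$ with $\max_jT^j\|r_j\|\leq p^{-2}$. This maximum is then $\asymp1$, and $\theta^{-2}\ll T\ll\theta^{-A}$.

As $P$ has bounded degree, $\|P(s)\|\gg1$ on a proportion $\gg1$ of the ball $|s|_p\leq T$. So this ball contains an $s_0$ with
$$\|P(s_0)\|\gg1,\qquad e(u(s_0)z)+e(u(s_0)z')\ll\theta^c.$$
We have $[N,P(s_0)]=P'(s_0)=O(1/T)$. Hence $P(s_0)$ is within $O(\theta^2)$ of a vector
$$w=\sum_{V_k\subset\mathfrak{r}}w_kN^k,\qquad 1\ll\|w\|\leq p^{-2}.$$
For $|s|_p\leq1/\theta$ we have $P(s_0+s)=w+O(\theta)$, and
$$u(s_0+s)z'=(g_\infty,\exp P(s_0+s))\,u(s_0+s)z.$$
Averaging over $s$ shows that $\sigma_{u(s_0)z'}$ is within $O(\theta)$ of $\exp(w)\sigma_{u(s_0)z}$. It follows that $\Delta(\exp w)\ll\theta^{c_1}$ for some $c_1>0$.

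\medskip\noindent\emph{Step 4: a new admissible vector.} By \eqref{Delta}, $\Delta(\exp(jw))\ll j\theta^{c_1}$ for $j\in\N$. The integers $1\leq j\leq\theta^{-c_1/2}$ are $O(\theta^{c_1/2})$-dense in $\Z_p$. So $\sup_{s\in\Z_p}\Delta(\exp(sw))$ is negligible.

Conjugating by a fixed diagonal element of $H$ gives the same conclusion for $\sum_k\lambda^{2k}w_kN^k$, for each $\lambda\in\{1,\ldots,n\}$. These vectors commute. Inverting a Vandermonde matrix, we obtain the conclusion for a fixed nonzero multiple of each $w_kN^k$. Along a subsequence there is a fixed $k$ with $|w_k|_p\gg1$. Then $N^k\in\mathfrak{r}$ is admissible for that subsequence, contrary to the maximality of $\mathfrak{s}$.
\end{proof}

By Lemma \ref{all} the group $S$ is open. Conjugation by the diagonal elements of $H$ dilates every root subgroup, so $S$ and $H$ generate $\SL_d(\Q_p)$. Since $S$ has finite index in $\SL_d(\Z_p)$, it follows from \eqref{Delta} that $\sup_{\SL_d(\Z_p)}\Delta$ is negligible.

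Let $f$ be a $1$-Lipschitz function on $\L$ with mean zero. Take a diagonal $a\in H$ with $\|a\|\asymp e^{\epsilon t}$. For $k\in\SL_d(\Z_p)$ we have $\Delta(ak)\leq\|a\|^2\Delta(k)$. So for small $\epsilon$ the difference $\int f\,d\nu_t-\int T_af\,d\nu_t$ is negligible, uniformly in $f$.

The function $T_af$ is also $1$-Lipschitz on $\L$. By \eqref{Hecke}, $|T_af|\ll\rho+\rho^{-C}\|a\|^{-c}$ on $\{\sys\geq\rho\}$. Take $\rho$ to be a small power of $1/\|a\|$ and use Lemma \ref{nonconc}. We find that $\mathbf{d}(\nu_t,m)$ is negligible. This contradiction proves Proposition \ref{orbit}. \qed

\subsection{From the orbit to the curve}
We localise by averaging along a unipotent flow, as in \cite{Ven}.

\begin{proof}[Proof of Theorem \ref{curve}]
Let $f$ have mean zero and $\|f\|\leq1$, and let $U\subset[0,1]$ be an interval of small length $\rho$. Up to an error $O(\rho)$, the average of $f(\Lambda_t(x))$ over $U$ equals the average of $f(g_t\iota(h)\Z^d)$ over the box
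$$\{h=bu_x:b\in B,\ \|b-1\|\leq\rho,\ x\in U\}.$$
Let $1\leq T\leq K^{1/4}$. For $0\leq s\leq T$, left translation by $u_{s/K}$ changes this box by a proportion $O(T/(K\rho))$ of its measure. By \eqref{v} we may replace $f$ by $f^T=T^{-1}\int_0^Tf\circ v(s)\,ds$, at a cost $O(T^3/(K\rho))$.

We have $\|f^T\|\ll T^2$, and $\int|f^T|\,dm\ll T^{-c}$ by \eqref{mixing}. The box has measure $\asymp\rho^3$. By Proposition \ref{orbit} the new average is
$$\ll\rho^{-3}\int|f^T|\,d\nu_t\ll\rho^{-3}(T^{-c}+T^2K^{-c}).$$
Take $T$ to be a small power of $K$, and $\rho$ comparable to a small power of $1/T$. Then all the errors are $O(K^{-c})$. Finally, divide $[0,1]$ into intervals of length $\rho$, and freeze the first variable of $\Psi$ on each.
\end{proof}

\section{Proof of Theorem \ref{fractal}}\label{sec fractal}
Adding a word to the front of a continued fraction moves $\Lambda_t(x)$, up to a small error, by a matrix commuting with $g_t$. When $n\geq2$, different words give matrices that are far apart. This produces cancellation, and for $\delta$ near $1$ the cancellation outweighs the cost of replacing $\mu$ by Lebesgue measure. The translation of an iterated function system into matrices acting on $\L$ is due to Simmons and Weiss \cite{SW}. The balancing of a spectral gap against large dimension appears in \cite{KL}.

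\subsection{Changing the first partial quotients}
Write $\phi_I(y)=(a_Iy+b_I)/(c_Iy+d_I)$, with non-negative integer coefficients and determinant $\epsilon_I=\pm1$. For $y\in[0,1]$ put $q_I=c_Iy+d_I$ and $\zeta_I=c_I/q_I$. Define matrices $D_I$ and $U(\zeta)$ by
$$D_Ie_j=\epsilon_I^jq_I^{n-2j}e_j,\qquad U(\zeta)e_0=e_0,\qquad U(\zeta)e_j=Y^j(1+\zeta Y)^{n-j}\quad(j\geq1).$$
The $U(\zeta)$ form a one-parameter group. Let $h_I(y)=D_I^{-1}U(-\zeta_I)$, which has determinant $\pm1$.

\begin{lemma}\label{prefix}
Let $Q$ be large, $y\in[0,1]$ and $I\in\W(Q^{-2})$.
\begin{enumerate}
\item The distance from $\Lambda_t(\phi_I(y))$ to $h_I(y)\Lambda_t(y)$ is $O(Q^C/K)$.
\item For $T\geq1$ there are $O(T)$ words $I'\in\W(Q^{-2})$ with $\|h_I(y)h_{I'}(y)^{-1}\|\leq T$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $c_I\asymp d_I\asymp q_I\asymp Q$. Put $x=\phi_I(y)$. The map $P\mapsto\tilde P=(c_IY+d_I)^nP(\phi_I(Y))$ permutes the integer polynomials of degree at most $n$. Also
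$$\phi_I(y+Y)=x+\frac{\epsilon_IY}{q_I^2(1+\zeta_IY)}.$$
So if $P(x+Y)=\sum_jP_jY^j$, then
$$\tilde P(y+Y)=\sum_{j=0}^nP_j\,\epsilon_I^jq_I^{n-2j}\,Y^j(1+\zeta_IY)^{n-j}.$$
This writes $\iota(u_y)\Z^d$ as the image of $\iota(u_x)\Z^d$ under a lower triangular matrix. Its conjugate by $g_t$ is $U(\zeta_I)D_I+O(Q^n/K)$, which proves statement 1.

For statement 2, the entry of $D_I^{-1}U(\zeta_{I'}-\zeta_I)D_{I'}$ in position $(2,1)$ has absolute value
$$(n-1)\,q_I^{4-n}q_{I'}^{n-2}\,|\zeta_I-\zeta_{I'}|\asymp Q^2\Big|\frac{d_I}{c_I}-\frac{d_{I'}}{c_{I'}}\Big|.$$
This is the step that has no counterpart for $n=1$. Distinct fractions $d_I/c_I$ are $\gg Q^{-2}$ apart. Each arises from at most two words, because the reverse of $I$ is a continued fraction expansion of $d_I/c_I$. The statement follows.
\end{proof}

\subsection{Averages over small cylinders}
\begin{proof}[Proof of Theorem \ref{fractal}]
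We may assume that $\delta\geq3/4$, that $t$ is large, and that $f$ has mean zero and $\|f\|\leq1$. Put $Q=K^\beta$ and $R=K^\eta$, where $\beta=\beta(n)$ is small and $\eta_0\leq\beta$. Below, $I$ runs over $\W(Q^{-2})$ and $L$ over $\W(RQ^2/K)$.

The cylinders $X_{IL}$ partition $X$ and have diameter $\asymp R/K$. On each of them $\omega$ varies by $O(1/R)$. It is therefore enough to bound
$$\Sigma:=\sum_{I,L}\Big|\int_{X_{IL}}f(\Lambda_t(x))\,d\mu(x)\Big|.$$
The number of terms is $\asymp Q^{2\delta}/\mu(X_L)$ for every $L$. By Cauchy--Schwarz,
$$\Sigma^2\ll\sum_L\frac{Q^{2\delta}}{\mu(X_L)}\iint_{X_L^2}\sum_I|\phi_I'(y)\phi_I'(y')|^\delta f(\Lambda_t(\phi_Iy))f(\Lambda_t(\phi_Iy'))\,d\mu(y)\,d\mu(y').$$

Put $s=K(y'-y)/Q^2$ and $\lambda_I(y)=Q^2\phi_I'(y)$. Then $|s|\ll R$, $|\lambda_I|\asymp1$, and
$$K(\phi_Iy'-\phi_Iy)=\lambda_I(y)s+O(Q^C/K).$$
Let $f_s=f\cdot(f\circ v(s))$, and define
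$$\Psi(s,y,\Lambda)=Q^{-2\delta}\sum_I|\lambda_I(y)|^{2\delta}f_{\lambda_I(y)s}(h_I(y)\Lambda).$$
By \eqref{v} and statement 1 of Lemma \ref{prefix},
\begin{equation}\label{Sigma}
\Sigma^2\ll\frac{Q^C}{K}+\sum_L\frac1{\mu(X_L)}\iint_{X_L^2}|\Psi(s,y,\Lambda_t(y))|\,d\mu(y)\,d\mu(y').
\end{equation}

Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0(s,y)=\int\Psi\,dm$. By \eqref{mixing}, $|\Psi_0|\ll(1+|s|)^{-c}$. For fixed $y$, the $y'\in X_L$ with $|s|\leq R^{1/2}$ have relative measure $O(R^{-\delta/2})$. So $\Psi_0$ contributes $O(R^{-c})$ to \eqref{Sigma}.

We turn to $\Psi_1$. Expand its square and apply \eqref{mixing} to each pair $I,I'$, noting that $\|f_{\lambda_Is}\|\ll R^2$. There are $\asymp Q^{2\delta}$ words $I$. Statement 2 of Lemma \ref{prefix}, with $T=Q$, gives
$$\int|\Psi_1(s,y,\Lambda)|^2\,dm(\Lambda)\ll R^4(Q^{1-2\delta}+Q^{-c})\ll R^4Q^{-2c_2},$$
where $c_2=c_2(n)\in(0,1)$.

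Fix $s$. The function $|\Psi_1(s,\cdot,\cdot)|$ has Lipschitz constant $O(Q^C)$ on $[0,1]\times\L$. Hence $y\mapsto|\Psi_1(s,y,\Lambda_t(y))|$ has Lipschitz constant $O(Q^CK)$. The convolution of $\mu$ with the uniform measure on $[0,K^{-2}]$ has density $O(K^{2(1-\delta)})$. By Theorem \ref{curve},
\begin{align*}
\int|\Psi_1(s,y,\Lambda_t(y))|\,d\mu(y)&\ll Q^C/K+K^{2(1-\delta)}\int_0^1|\Psi_1(s,y,\Lambda_t(y))|\,dy\\
&\ll K^{2(1-\delta)}\big(R^2Q^{-c_2}+Q^CK^{-c}\big).
\end{align*}
We fix $\beta$ so small that $Q^CK^{-c}\leq Q^{-1}$, here and in \eqref{Sigma}.

The function $\Psi_1$ has Lipschitz constant $O(1)$ in $s$. So $\sup_s|\Psi_1|$ is at most $O(1/R)$ plus the sum of $|\Psi_1|$ over a grid of $O(R^2)$ values of $s$. Altogether
$$\Sigma^2\ll R^{-c}+R^4K^{2(1-\delta)}Q^{-c_2}.$$
Take $\eta_0=c_2\beta/16$ and $\delta_n=1-c_2\beta/8$. The last term is then at most $K^{-c_2\beta/2}$, and the theorem follows.
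\end{proof}

\section{Proofs of Theorem \ref{Khintchine} and Theorem \ref{dimension}}\label{sec dioph}
In this section $t$ is an integer, and $K^{-\kappa}$ denotes the saving in Theorem \ref{fractal} for $\eta=\eta_0$. Thus $\kappa$ depends only on $n$. We ignore the countably many algebraic points of $X$.

\subsection{Two families of targets}
Let $0<\theta\leq1$. Suppose $|x-\alpha|\ll\theta/K$ for some $\alpha\in\mathbb{A}_n$ with $H(\alpha)\leq e^t$. The minimal polynomial of $\alpha$ gives a nonzero $w\in\Lambda_t(x)$ with $|w_0|\ll\theta$ and $\|w\|\ll1$. Every lattice within distance $\theta/2$ has a vector of the same kind. By the Siegel--Rogers bound, the lattices $\Lambda_t(x)$ that arise lie in a set whose indicator has a majorant $f$ with $\int f\,dm\ll\theta$ and $\|f\|\ll1/\theta$. Theorem \ref{fractal} now gives
\begin{equation}\label{upper}
\mu\{x:|x-\alpha|\ll\theta/K\textrm{ for some }\alpha\in\mathbb{A}_n,\ H(\alpha)\leq e^t\}\ll\theta+\theta^{-1}K^{-\kappa}.
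\end{equation}

For lower bounds, fix a Lipschitz function $\chi:\SL_d(\R)\to[0,1]$ with $\chi(1)=1$, supported in a very small neighbourhood of the identity. For $g$ in this neighbourhood put
$$F_\theta(g\Z^d)=\chi(g)\max\{0,1-|g_{01}|/\theta\},$$
and let $F_\theta$ vanish elsewhere on $\L$. Then $\|F_\theta\|\ll1/\theta$ and $\int F_\theta\,dm\asymp\theta$.

\begin{lemma}\label{targets}
Let $t$ be large and $G=\{x\in X:F_\theta(\Lambda_t(x))>0\}$.
\begin{enumerate}
\item Each $x\in G$ is within $4\theta/K$ of some $\alpha\in\mathbb{A}_n$ with $H(\alpha)\leq C_0e^t$, where $C_0=C_0(n)\geq1$.
\item The part of $G$ in an interval of length $1/K$ is covered by $O(1)$ intervals of length $\theta/K$.
\item $\int F_\theta\cdot(F_{\theta'}\circ g_j)\,dm\ll\theta\theta'$ for all integers $j\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in G$ and write $\Lambda_t(x)=g\Z^d$ with $\chi(g)>0$. The vector $ge_1$ comes from an integer polynomial $P$ with coefficients $O(e^t)$, $|P(x)|\leq\theta e^{-nt}$ and $P'(x)\geq e^t/2$. So $P$ has a real root within $4\theta/K$ of $x$. By Gelfond's inequality \cite[Appendix A]{Bug} this root has height $O(e^t)$. This is statement 1.

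Suppose also that $x+s/K\in G$, with $|s|$ less than a small constant. By \eqref{v}, the representative of $\Lambda_t(x+s/K)$ near the identity is $v_t(s)g$. Its entry in position $(0,1)$ is $g_{01}+sg_{11}+O(s^2/K)$. Hence $|s|\ll\theta$, which gives statement 2.

If $F_\theta(\Lambda)F_{\theta'}(g_j\Lambda)>0$, then $\Lambda$ has primitive vectors $w$ and $w'$ in fixed boxes of volumes $O(\theta)$ and $O(\theta')$. The coordinates $w_1$ and $e^{-j}w_1'$ are both close to $1$. So $w'\neq\pm w$, and the two vectors are independent. Statement 3 follows from the Siegel--Rogers bound.
\end{proof}

\subsection{Proof of Theorem \ref{Khintchine}}
By monotonicity, for any fixed $a>0$ the series $\sum_HH^n\psi(H)$ and $\sum_tK_t\psi(ae^t)$ converge or diverge together.

Suppose they converge. Apply \eqref{upper} with $\theta=K_t\psi(e^{t-1})+t^{-2}$ to the $\alpha$ with $e^{t-1}\leq H(\alpha)\leq e^t$. The resulting bounds are summable in $t$. So $\mu(W_n(\psi))=0$ by the Borel--Cantelli lemma.

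Suppose they diverge. We use a second moment estimate inside each cylinder, followed by a density argument, as in \cite{LSV,Bak}. Put $\theta_t=\min\{1,K_t\psi(C_0e^t)/5\}$, and keep only those $t$ with $\theta_t\geq t^{-2}$. The sum of the remaining $\theta_t$ still diverges. Let $Y_t(x)=F_{\theta_t}(\Lambda_t(x))$. By Lemma \ref{targets}, $x\in W_n(\psi)$ whenever $Y_t(x)>0$ for infinitely many $t$.

Fix a cylinder $X_I$. Its indicator is Lipschitz on $X$. We claim that for $l>k$, with $k$ large in terms of $I$,
\begin{equation}\label{moments}
\int_{X_I}Y_k\,d\mu\asymp\theta_k\,\mu(X_I),\qquad\int_{X_I}Y_kY_l\,d\mu\ll\theta_k\theta_l\,\mu(X_I)+e^{-cl},
\end{equation}
with constants independent of $I$. The first estimate is immediate from Theorem \ref{fractal}. For the second there are two cases.

If $l\leq(1+\kappa/2)k$, apply Theorem \ref{fractal} at time $k$ to $F_{\theta_k}\cdot(F_{\theta_l}\circ g_{l-k})$. This function has norm $O(l^2K_k^{\kappa/2})$, and its mean is $O(\theta_k\theta_l)$ by Lemma \ref{targets}.

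If $l>(1+\kappa/2)k$, then $\omega=1_{X_I}Y_k$ has Lipschitz constant $O(k^2K_k)$. This is at most $K_l^{1-2\eta}$ for a suitable $\eta=\eta(n)$. Apply Theorem \ref{fractal} at time $l$ to $\omega$ and $F_{\theta_l}$. This proves \eqref{moments}.

The errors $e^{-cl}$ are summable over $k<l$, and $Y_k^2\leq Y_k$. By Cauchy--Schwarz, for every large $k_0$,
$$\mu\Big(X_I\cap\bigcup_{k\geq k_0}\{Y_k>0\}\Big)\geq\limsup_{k_1\to\infty}\frac{\big(\int_{X_I}\sum_{k=k_0}^{k_1}Y_k\,d\mu\big)^2}{\int_{X_I}\big(\sum_{k=k_0}^{k_1}Y_k\big)^2\,d\mu}\gg\mu(X_I).$$
Hence $\mu(W_n(\psi)\cap X_I)\gg\mu(X_I)$ for every cylinder, with a uniform constant. By the martingale convergence theorem, $\mu(W_n(\psi))=1$. \qed

\subsection{Proof of Theorem \ref{dimension}}
Put $\tau=(w+1)/(n+1)$ and $s=\delta-1+1/\tau$. Choose $\varepsilon_n$ so that $\tau-1\leq\min\{\kappa,1\}/3$. As $\delta\geq3/4$, we have $s\geq1/2$.

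\subsubsection{The upper bound}
We may assume $\tau>1$. Let $1<\tau'<\tau$ and $r=K^{-\tau'}$. Let $E_t$ be the set of $x\in X$ within $r$ of some $\alpha\in\mathbb{A}_n$ with $H(\alpha)\leq e^t$. Every $x\in X$ with $w_n^*(x)\geq w$ lies in infinitely many $E_t$.

By \eqref{upper} the $r$-neighbourhood of $E_t$ has measure $O(K^{1-\tau'})$. So $E_t$ meets $O(K^{1-\tau'}r^{-\delta})$ cylinders of $\W(r)$. The Hausdorff--Cantelli lemma bounds the dimension by $\delta-1+1/\tau'$. Now let $\tau'\to\tau$.

\subsubsection{The lower bound}
Put $\theta=K^{1-\tau}$, $r=K^{-\tau}$ and $\ell=K^{-1/2}$, so that $\theta r^{-\delta}=r^{-s}$. Let $G$ be as in Lemma \ref{targets}. Call $I\in\W(\ell)$ \emph{good} if
$$\int_{X_I}F_\theta(\Lambda_t(x))\,d\mu\geq\tfrac12\,\mu(X_I)\int F_\theta\,dm.$$
The indicator of the union of the other cylinders has Lipschitz constant $O(K^{1/2})$ on $X$. By Theorem \ref{fractal} this union has measure $O(\theta^{-2}K^{-\kappa})$, which tends to zero.

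A good cylinder meets $G$ in measure $\gg\theta\ell^\delta$. So it contains $\gg\ell^\delta r^{-s}$ cylinders of $\W(r)$ that meet $G$, and this quantity tends to infinity. Select $\asymp\ell^\delta r^{-s}$ of them in each good cylinder. The selected cylinders have three properties.
\begin{itemize}
\item[(a)] A fixed cylinder $X_L$ contains $\asymp\mu(X_L)r^{-s}$ of them, once $t$ is large.
\item[(b)] An interval of length $\rho\geq\ell$ meets $O(\rho^\delta r^{-s})$ of them.
\item[(c)] An interval of length $\rho\in[r,\ell]$ meets $O(\rho^sr^{-s})$ of them.
\end{itemize}
Only (c) needs proof. By statement 2 of Lemma \ref{targets}, the number in question is $O(\max\{1,\rho K\}^\delta)$. This suffices if $\rho K\leq1$. If $1\leq\rho K\leq K^{1/2}$, then $(\rho K)^{\delta-s}\leq K^{(\tau-1)/2}\leq\theta^{-s}$. So $(\rho K)^\delta\leq(\rho/r)^s$, as required.

Fix $0<s'<s$ and a rapidly increasing sequence $t_1<t_2<\cdots$, with corresponding parameters $r_j$ and $\ell_j$. Level $0$ consists of $X$. Level $j$ consists of the cylinders selected at time $t_j$ that lie in a cylinder of level $j-1$. Define a probability measure by dividing the mass of each cylinder equally among those of the next level inside it. By (a), a cylinder of level $j$ has mass at most $r_j^{s'}$ if the sequence grows fast enough.

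An interval of length $\rho\in[r_{j+1},r_j)$ meets $O(1)$ cylinders of level $j$. If $\rho\geq\ell_{j+1}$, then by (a) and (b) its mass is $O(r_j^{s'}(\rho/r_j)^\delta)=O(\rho^{s'})$. Otherwise (a) and (c) bound its mass by $O(\rho^sr_j^{-\delta})$. This is also $O(\rho^{s'})$ when $t_{j+1}$ is large enough.

By the mass distribution principle, the intersection of all levels has dimension at least $s'$. By statement 1 of Lemma \ref{targets}, each of its points is within $O(e^{-(w+1)t_j})$ of an element of $\mathbb{A}_n$ of height $O(e^{t_j})$, for every $j$. So these points satisfy $w_n^*\geq w$. Letting $s'\to s$ completes the proof. \qed

\section{Smaller sets and further directions}\label{sec further}
The hypothesis $\delta>\delta_n$ is essential only where $\mu$ is compared with Lebesgue measure in Section \ref{sec fractal}. We leave the following questions open.
\begin{enumerate}
\item Does Theorem \ref{Khintchine} hold for every $\D$, for example for $\D=\{1,2\}$?
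\item Does Corollary \ref{Bad} hold for all $w\geq n$?
\item What is the dimension of $\{x\in X:w_n^*(x)\geq w\}$ for large $w$? It is positive by \cite{Bak}, so the formula of Theorem \ref{dimension} must eventually give way to another.
\end{enumerate}

\end{document}
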